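\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\di}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\U}{\mathbf U}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title{Transonic Euler Flows in Approximate and Slender de Laval Nozzles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

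\begin{abstract}
We prove existence, local uniqueness and Sobolev regularity of subsonic--supersonic solutions of the steady full Euler system in convergent--divergent Riemannian manifolds of any dimension, with or without walls. The metric may be perturbed, and so may the tangential velocity, Bernoulli function and entropy at the entry. As a consequence, every sufficiently slender Euclidean de Laval nozzle with a straight inlet and a nondegenerate throat carries a classical transonic flow, whatever the shape of its cross sections. The quasi-one-dimensional model approximates this flow with an error of optimal order. An example shows that slenderness cannot be omitted. The proof combines a nonlocal multiplier for a symmetric system of mixed type with an iteration that loses no derivatives.
\end{abstract}

\section{Introduction}

A gas that enters a de Laval nozzle subsonically can become sonic near the throat and leave supersonically, with no shock in between. The quasi-one-dimensional model predicts this flow from the area of the cross sections alone \cite{CF}, and formal expansions describe it near the throat \cite{Be,Ha}. It is harder to prove that the Euler equations have such a solution in a prescribed nozzle. The equations change type on an unknown surface, and there is no explicit solution to perturb. Kuz'min \cite{K1,K2} solved perturbation problems around a given accelerating planar flow. Wang and Xin \cite{WaX} constructed planar potential flows when the wall $z=f(x)$ is very flat at the throat, $f''(x)=o(x^2)$.

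Yuan and He \cite{YH} replaced the nozzle by a two-dimensional Riemannian cylinder in which the quasi-one-dimensional flow is exact. They proved that this flow is stable, among potential flows, under perturbation of the tangential velocity at the entry. Several later works also start from a model with a one-dimensional transonic solution. Weng and Xin treated rotational flows for a quasi-two-dimensional model \cite{WX1}, and three-dimensional irrotational and Beltrami flows driven by an external force in a straight cylinder \cite{WX2}. In \cite{WX2} general three-dimensional vorticity is left open because of a loss of derivatives. For the Euler--Poisson system see \cite{BDX}. Recently Weng and Yang \cite{WY} allowed general vorticity and entropy for spiral flows in an annular cylinder. There the sections are tori and the velocity normal to them is subsonic everywhere, so there are no walls and no throat.

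In this paper we extend the theorem of \cite{YH} to the full Euler system in every dimension, with general small vorticity, variable entropy, solid walls and a perturbed metric (Theorem \ref{main}). The dependence of the estimates on the length $1/\e$ of the manifold is explicit. This allows us to pass to real nozzles, because in suitable coordinates a Euclidean nozzle with wall slope $O(\e)$ differs from an approximate nozzle by only $O(\e^2)$. For small $\e$ we obtain a locally unique transonic flow, which differs from the quasi-one-dimensional flow by $O(\e^2)$ (Theorem \ref{real}). To our knowledge this is the first existence theorem for classical transonic flow in a general class of prescribed nozzles with curved throats, even for planar potential flow. The same statement without slenderness is false (Proposition \ref{counter}). We do not treat degenerate throats, the smallness required depends on the Sobolev index, and uniqueness is proved only near the constructed flow.

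We work with a symmetric first-order system in the sense of Friedrichs \cite{Fr}, as \cite{WY} does for spiral flows. Differentiation along the nozzle improves positivity at the throat. This is used in \cite{K2,YH}, and is analogous to the red-shift effect \cite{DR}. Transversal derivatives are recovered from the vorticity, as for unsteady flows in \cite{Sc}. The main new ingredient is the multiplier \eqref{mult}, which gives the basic estimate, uniformly in $\e$, and also the existence of solutions.

Section 2 formulates the problem, Section 3 solves the linear problem, and Section 4 states and proves the main results.

\section{Formulation of the problem}

Fix $d\ge2$ and an integer $m>d/2+1$. Let $(\Sigma,\sigma)$ be a compact connected Riemannian manifold of dimension $d-1$, with smooth, possibly empty, boundary and outer normal $\nu$. The symbols $\nabla$ and $\di$ refer to $\sigma$, which also identifies vectors with covectors. Let $h(x)$, $-1\le x\le\ell$, be a smooth family of metrics on $\Sigma$, where $\ell>0$. We assume that $d\mathrm{vol}_{h(x)}=n(x)\,d\mathrm{vol}_\sigma$ and
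\begin{equation}\label{throat}
n(x)>n(0)\quad\text{for }x\ne0,\qquad n''(0)>0.
\end{equation}
For $0<\e\le1$ the \emph{approximate nozzle} is
\[
\M=\{(s,y):-1\le\e s\le\ell,\ y\in\Sigma\},\qquad g_0=ds^2+h(\e s).
\]
We always write $x=\e s$. The entry $\Sigma^-$ is $\{s=s_0\}$ with $s_0=-1/\e$, the exit $\Sigma^+$ is $\{s=s_1\}$ with $s_1=\ell/\e$, and the wall is $\{y\in\p\Sigma\}$.

We give $\M$ a smooth metric $g=g_0+b$. Put $b_{00}=b(\p_s,\p_s)$, and let $b_0$ be the restriction of $b(\p_s,\cdot)$ to $T\Sigma$. If $\p\Sigma=\emptyset$, put $\Sigma_0=\Sigma$. Otherwise fix a compact smooth domain $\Sigma_0$ in the interior of $\Sigma$, and assume that $h$ is constant and $b=0$ near the entry.

We write $\norm{\cdot}_k$ for the $H^k(\M)$ norm defined by $ds^2+\sigma$, and $\langle\cdot,\cdot\rangle$ for the $L^2(\M)$ product. The $H^k(\Sigma)$ and $H^k(\Sigma_0)$ norms at the entry are $|\cdot|_k$ and $|\cdot|_{k,\Sigma_0}$. The letter $D$ denotes all first derivatives, and
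\[
[b]=\norm{b}_{m+1}+\e^{-1}\norm{\p_sb}_m .
\]
Unless stated otherwise, constants, including those in $\lesssim$, are independent of $\e$. This holds for the Sobolev, trace, product and interpolation inequalities, since $\M$ is a union of pieces of unit size. The one-dimensional trace inequality gives $|b|_m\lesssim\e^{1/2}[b]$.

A steady flow $\U=(\rho,u,p)$ of a polytropic gas, with $p=S\rho^\gamma$ and $\gamma>1$, satisfies
\begin{equation}\label{euler}
\di_g(\rho u)=0,\qquad \rho\nabla^g_uu+\operatorname{grad}_gp=0,\qquad u(S)=0.
\end{equation}
Let $q=|u|_g$, $c^2=\gamma p/\rho$, $M=q/c$, $B=q^2/2+c^2/(\gamma-1)$ and $K=(B,S)$. The boundary conditions are
\begin{equation}\label{bc}
u\text{ is tangent to the wall},\qquad K=K_0,\quad g(u,\cdot)|_{T\Sigma}=\tau\quad\text{on }\Sigma^-,
\end{equation}
where the $1$-form $\tau$ is supported in $\Sigma_0$. Nothing is prescribed at the exit.

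Fix a constant $\bar K$ with positive components. For $K=\bar K$, the flux $\rho q$ is a function of $q$. It vanishes at both ends of its range, and its only critical point is a nondegenerate maximum $\rho_*c_*$ at the sonic speed. By \eqref{throat} and the Morse lemma, the equation $\bar\rho\bar q\,n(x)=\rho_*c_*n(0)$ has a smooth solution $\bar q(x)$ which is subsonic for $x<0$ and supersonic for $x>0$, with $\bar M'(0)>0$. The \emph{background flow} $\bar\U=(\bar\rho,\bar q\p_s,\bar p)$ solves \eqref{euler} for $g=g_0$.

For a nearby flow write $u=(q/N)X$, where $X=\p_s+v$, $v$ is tangent to $\Sigma$, and $N=|X|_g$. We regard $N$ as a function of $(s,y,v)$, and $\rho,q$ as functions of $(p,K)$, so that $\rho_p=c^{-2}$ and $q_p=-1/(\rho q)$. Let $J$ be the density of $d\mathrm{vol}_g$ with respect to $ds\,d\mathrm{vol}_\sigma$. In local coordinates on $\Sigma$, system \eqref{euler} is equivalent to
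\begin{equation}\label{red}
XK=0,\qquad X\log\frac{J\rho q}{N}+\di v=0,\qquad \frac{\rho q}{N}\big(X(qN_v)-qN_y\big)+\p_yp=0.
\end{equation}
Indeed, the second equation is conservation of mass, and the third is the momentum equation restricted to $T\Sigma$. Given $XS=0$, the component of the momentum equation along $u$ is $XB=0$. The last condition in \eqref{bc} reads $qN_v=\tau$.

Introduce $P$, $V$ and $U$ by
\begin{equation}\label{P}
p=\bar p+\bar\rho\bar q\big(P+\tfrac12\bar q\,b_{00}\big),\qquad V=(P,v),\qquad U=(V,K-\bar K,b).
\end{equation}
Divide the third equation of \eqref{red} by $\bar\rho\bar q$, and use $XK=0$ to remove all derivatives of $K$. The derivatives of $V$ then occur in the combination $A\nabla_XV+\D V$. Here $\nabla_X=\p_s+\nabla_v$, $\D(P,w)=(\di w,\nabla P)$, and $A=A(x,y,U)$ is the symmetric matrix
\[
A=\begin{pmatrix}a&\beta^{T}\\ \beta&G\end{pmatrix},\qquad
a=\bar\rho\bar q\,\frac{M^2-1}{\rho q^2},\quad \beta=-\frac{N_v}{N},\quad G=\frac{\rho q^2N_{vv}}{\bar\rho\bar qN}.
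\]
At $U=0$ it equals $A_0=\operatorname{diag}(a_0,G_0)$, with $a_0=(\bar M^2-1)/\bar q$ and $G_0=\bar qh$. We write $A_0'=\p_sA_0$.

The function $\log(J\rho q/N)$ is constant for the background flow. Its linear part in $U$ has the form $a_0P+k_1(x)\cdot(K-\bar K)+k_2(x,y)\cdot b$. The linear part of the third equation is $\p_s(G_0v+\bar qb_0)+\nabla P$, because the term $b_{00}$ in \eqref{P} cancels the contribution of $N_y$. Hence \eqref{red} becomes
\begin{gather}
XK=0,\qquad A\nabla_XV+A_0'V+\D V=F(U,Db),\label{sys}\\
F=-\big((\p_sk_1)\cdot(K-\bar K)+\p_s(k_2\cdot b),\ \p_s(\bar qb_0)\big)+O_2(U,Db).\label{F}
\end{gather}
Here $O_2$ denotes a smooth function of $(x,y,\e)$ and the listed arguments, which vanishes to second order in the listed arguments. With subscripts $1,2$ for the scalar and vector components, the last condition in \eqref{bc} is
\begin{equation}\label{alpha}
(AV)_2=\alpha(U):=\tau+(AV)_2-qN_v=\tau-\bar qb_0+O_2(U)\qquad\text{on }\Sigma^-.
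\end{equation}

We have $xa_0(x)>0$ for $x\neq0$, $(da_0/dx)(0)>0$, and $G_0>0$. Choosing first $\mu$ large and then $\eta>0$ small, we obtain $c_0>0$ such that
\begin{equation}\label{pos}
A_0'+\mu\e A_0\ge c_0\e I\qquad\text{for }x\ge-2\eta .
\end{equation}
We fix a smooth nondecreasing function $\zeta(x)$, equal to $0$ for $x\le-2\eta$ and to $1$ for $x\ge-\eta$.

The edge where the entry meets the wall is treated by reflection. Call a smooth field \emph{even} (respectively \emph{odd}) if its $s$-derivatives of odd (respectively even) order vanish on $\{s_0\}\times(\Sigma\setminus\Sigma_0)$. This is no condition if $\p\Sigma=\emptyset$. Let $\cS$ be the space of smooth $V=(P,w)$ with $P$ even, $w$ odd and $w\cdot\nu=0$ on the wall. Let $\bar\cS$ be its completion in the norm
\[
\tn V=\norm V_m+|V|_{m,\Sigma_0}.
\]
Smooth data $(F,\alpha)$ are \emph{admissible} if $F_1$ is odd, $F_2$ is even and $\alpha$ is supported in $\Sigma_0$. Coefficients have \emph{the right parity} if $a,G$ are even and $\beta,v$ are odd. If there is a wall, then near the entry \eqref{red} is invariant under $(s-s_0,v)\mapsto(s_0-s,-v)$. So if $V\in\cS$, $K$ is even and $\tau$ is smooth, then the coefficients in \eqref{sys} have the right parity and the data \eqref{F}, \eqref{alpha} are admissible.

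\section{Solvability of linear problem}

Let $A$ be a given symmetric matrix field, with blocks $a,\beta,G$, and let $X=\p_s+v$ with $v$ tangent to the wall. We seek $V=(P,w)$ such that
\begin{gather}
LV:=A\nabla_XV+A_0'V+\D V=F\qquad\text{in }\M,\label{lin}\\
(AV)_2=\alpha\quad\text{on }\Sigma^-,\qquad w\cdot\nu=0\quad\text{on the wall}.\label{linbc}
\end{gather}
Put $E=A-A_0$ and $\norm V_*=\norm V_0+\e^{-1/2}|V|_0$.

\begin{thm}\label{linthm}
There is $\kappa>0$, independent of $\e$, with the following properties.

{\rm(i)} If $\norm E_{C^1}+\norm v_{C^1}\le\kappa\e$, then every $H^1$ solution of \eqref{lin}, \eqref{linbc} satisfies
\begin{equation}\label{low}
\norm V_*\lesssim\e^{-1}\norm F_0+\e^{-1/2}|\alpha|_0 .
\end{equation}

{\rm(ii)} Suppose that $A,v$ are smooth, have the right parity, and satisfy $\norm E_m+|E|_{m,\Sigma_0}+\norm v_m\le\kappa\e$. Then for admissible data there is a unique solution $V\in\bar\cS$, and
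\begin{equation}\label{high}
\tn V\lesssim\cN:=\e^{-1}\norm F_m+\e^{-1/2}|\alpha|_m .
\end{equation}
\end{thm}

We deduce this from a result for an operator in conservation form.

\begin{thm}\label{consthm}
There is $\kappa'>0$, independent of $\e$, such that the following holds for every smooth symmetric $A$ with $|E|\le\kappa'$ and $|\p_sE|\le\kappa'\e$. Every $H^1$ solution of
\begin{equation}\label{cons}
\hat LV:=\p_s(AV)+\D V=F
\end{equation}
and \eqref{linbc} satisfies \eqref{low}. If $A$ has the right parity and the data are admissible, there is a solution in $\cS$.
\end{thm}

Three elementary facts will be used. First, $\D$ is skew-symmetric on each section, for fields whose vector part is tangent to the wall. Second, $A>0$ on $\Sigma^+$, while the identity $AV\cdot V=(a-\beta\cdot G^{-1}\beta)P^2+G^{-1}(AV)_2\cdot(AV)_2$ gives
\begin{equation}\label{entry}
|V|^2\lesssim-AV\cdot V+C|(AV)_2|^2\qquad\text{on }\Sigma^-.
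\end{equation}
Third, if $\norm v_m\le\kappa\e$ and $\kappa$ is small, then smooth tensor fields $Z$ satisfy
\begin{equation}\label{transport}
\norm Z_k\lesssim\e^{-1}\norm{\nabla_XZ}_k+\e^{-1/2}|Z|_k,\qquad 0\le k\le m .
\end{equation}
For $k=0$, pair $\nabla_XZ$ with $e^{-x}Z$; this needs only $\norm v_{C^1}\le\kappa\e$ and $Z\in H^1$. For $k>0$, apply that case to $\nabla^jZ$, $j\le k$, where the commutators are $O(\kappa\e\norm Z_k)$. Then use $\p_sZ=\nabla_XZ-\nabla_vZ$.

\begin{proof}[Proof of Theorem \ref{linthm}]
\emph{Step 1. Straightening the streamlines.} To prove (i) we may assume, by approximation in $C^1$, that $A$ and $v$ are smooth. Let $Y(s,\cdot):\Sigma\to\Sigma$ be the flow of $v$ starting at $s_0$, with differential $Y_y$ and Jacobian $j$. It is within $C\kappa$ of the identity in $C^1$. Transform unknowns and sources by
\[
\hat V=(P\circ Y,\ jY_y^{-1}w\circ Y),\qquad \check F=(jF_1\circ Y,\ Y_y^TF_2\circ Y),
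\]
and define $\hat A$ by $\hat A\hat V=(AV)\check{\ }$. Since $\check F\cdot\hat V=j\,(F\cdot V)\circ Y$, the matrix $\hat A$ is symmetric. The Piola identity gives $\D\hat V=(\D V)\check{\ }$, and differentiation along the flow gives
\[
\p_s(\hat A\hat V)+\D\hat V=(LV+RV)\check{\ },\qquad
R=\nabla_XA-A_0'+\operatorname{diag}\big(\di v,(\nabla v)^T\big)A .
\]
Here $|R|\lesssim\kappa\e$, $|\hat A-A_0|\lesssim\kappa$ and $|\p_s(\hat A-A_0)|\lesssim\kappa\e$. The boundary conditions are unchanged, and so are the parities when $v$ is odd. Thus Theorem \ref{consthm} applies to $L+R$. By absorption, \eqref{low} holds for $L+tR$, $0\le t\le1$. This proves (i).

In Steps 2--5 we prove \eqref{high} for $V\in\cS$. Put
\[
\cE=\cN+\kappa\norm V_m+\norm V_{m-1},\qquad L_0V=\p_s(A_0V)+\D V .
\]
Since $L-L_0=E\p_s+A\nabla_v$, the field $f=L_0V$ satisfies $\norm f_{m-1}\lesssim\cE$.

\step{Step 2. Subsonic region.} From $L_0V=f$ we get
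\begin{gather}
\p_sw=G_0^{-1}\big(f_2-(\p_sG_0)w-\nabla P\big),\label{ws}\\
\p_s^2(a_0P)-\di(G_0^{-1}\nabla P)=\p_sf_1-\di\big(G_0^{-1}(f_2-(\p_sG_0)w)\big).\notag
\end{gather}
The second equation is uniformly elliptic for $x\le-\eta/2$, and its right side is $O(\cE)$ in $H^{m-2}$. On the wall, \eqref{ws} and $\p_sw\cdot\nu=0$ give a conormal condition for $P$. On the entry we have the Neumann condition $\p_s(a_0P)=f_1-\di w$, where $w=G_0^{-1}(\alpha-(EV)_2)$. In both cases the data are $O(\cE)$ in $H^{m-3/2}$. Near the edge, reflect $P$ evenly and $w$ oddly across the entry. The reflected functions are smooth, and only the wall remains as a boundary.

Apply the local estimates for the conormal problem on patches of fixed size, sum them, and use \eqref{ws}. This gives
\begin{equation}\label{sub}
\norm{\p_s^mV}_{L^2(x\le-\eta)}\lesssim\cE .
\end{equation}

\step{Step 3. Sonic and supersonic regions.} The field $Z=\p_s^mV$ satisfies the wall condition, and
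\[
\norm{A\nabla_XZ+(m+1)A_0'Z+\D Z}_0\lesssim\norm F_m+\kappa\e\norm V_m+\e^2\norm V_{m-1}\lesssim\e\cE .
\]
Pair the expression on the left with $\zeta e^{-(2m+1)\mu x}Z$ and integrate by parts. The exit term is nonnegative, and the term containing $\p_s\zeta$ is $O(\e\cE^2)$ by \eqref{sub}. What remains is
\[
\int_\M\zeta e^{-(2m+1)\mu x}\big[(m+\tfrac12)(A_0'+\mu\e A_0)+O(\kappa\e)\big]Z\cdot Z .
\]
By \eqref{pos} and \eqref{sub}, $\norm Z_0^2\lesssim\cE^2+\cE\norm Z_0$. Hence $\norm{\p_s^mV}_0\lesssim\cE$.

\step{Step 4. Vorticity.} Write $\curl$ for the exterior derivative of $1$-forms on $\Sigma$. For a matrix field $H$, let $\curl_HV$ be the $2$-form with components $(H\nabla_iV)_{2,j}-(H\nabla_jV)_{2,i}$. It differs from $\curl(HV)_2$ by terms of the form $(\nabla H)V$. Put
\[
\Omega=\curl(G_0w)+\curl_EV .
\]
Take the curl of the vector part of \eqref{lin}. The term $\nabla P$ disappears, and the remaining second derivatives of $V$ are exactly those in $\nabla_X\Omega$. So $\nabla_X\Omega-\curl F_2$ is a sum of products, each containing one of $DE,v,\nabla v$ and one of $V,DV$. Any other factors are bounded multipliers on the algebra $H^{m-1}$. Therefore $\norm{\nabla_X\Omega}_{m-1}\lesssim\e\cE$.

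On the entry, $\Omega-\curl\alpha$ consists of terms $((\nabla E)V)_2$. These vanish outside $\Sigma_0$, where $\beta=w=0$. Thus $|\Omega|_{m-1}\lesssim|\alpha|_m+\kappa\e\norm V_m$. Now \eqref{transport} gives $\norm\Omega_{m-1}\lesssim\cE$, and so $\norm{\curl(G_0w)}_{m-1}\lesssim\cE$.

\step{Step 5. Transversal derivatives and the trace.} For $w$ tangent to $\p\Sigma$ and $j\ge1$, the Hodge estimate \cite[Ch.~5]{Ta} states that
\[
\norm w_{H^j(\Sigma)}\lesssim\norm{\di w}_{H^{j-1}(\Sigma)}+\norm{\curl(G_0w)}_{H^{j-1}(\Sigma)}+\norm w_{L^2(\Sigma)} .
\]
Apply it to $\p_s^kw$ on each section, and use $\D V=f-\p_s(A_0V)$. For $0\le k<m$ we find
\[
\norm{\p_s^kV}_{L^2_sH^{m-k}_y}\lesssim\norm{\p_s^{k+1}V}_{L^2_sH^{m-k-1}_y}+\cE .
\]
With Step 3 this gives $\norm V_m\lesssim\cE$. Take $\kappa$ small, interpolate $\norm V_{m-1}$ between $\norm V_m$ and $\norm V_0$, and use (i). We obtain $\norm V_m\lesssim\cN$.

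Next let $\xi$ be a cutoff equal to $1$ on $\{s_0\}\times\Sigma_0$ and vanishing near the wall and the exit. For $Z=\xi\nabla^mV$ we have $\norm{A\nabla_XZ+\D Z}_0\lesssim\cN$. Pairing with $Z$ gives $-\int_{\Sigma^-}AZ\cdot Z\lesssim\cN^2$. On the entry, $(AZ)_2-\xi\nabla^m\alpha$ is a commutator which vanishes outside $\Sigma_0$ and is $O(|V|_{m-1})$ in $L^2$. So \eqref{entry} yields $|Z|_0\lesssim\cN$, and \eqref{high} follows.

\step{Step 6. Existence.} Let $\mathcal Y$ be the completion of the admissible data in the norm $\norm F_m+|\alpha|_m$. The operator $T_tV=(LV+tRV,(AV)_2|_{\Sigma^-})$ maps $\cS$ into the admissible data. In this step $C'$ may depend on $\e$ and on high derivatives of $A$ and $v$. We have
\[
\norm{RV}_m\le C\kappa\e\norm V_m+C'\norm V_{m-1}.
\]
Hence \eqref{high}, interpolation and \eqref{low} for $L+tR$ give $\tn V\le C'\norm{T_tV}_{\mathcal Y}$, uniformly for $0\le t\le1$.

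By Step 1 and Theorem \ref{consthm}, $T_1$ has dense range. If $T_t$ has dense range, then $T_{t'}T_t^{-1}$ extends to an operator on $\mathcal Y$ within $C'|t-t'|$ of the identity. So $T_{t'}$ has dense range when $C'|t-t'|<1$. After finitely many steps, $T_0$ has dense range. Choose $V_j\in\cS$ with $T_0V_j\to(F,\alpha)$. By \eqref{high}, $V_j$ converges in $\bar\cS$ to a solution satisfying \eqref{high}. It is unique by (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{consthm}]
\emph{Step 1. The multiplier.} Given $\theta>0$, choose a smooth $\chi(x)\in[0,1]$ with $\chi=1$ for $x\le-2\eta$, $\chi=0$ near $[0,\ell]$, and $|x\chi'(x)|\le\theta$. A slowly varying function of $\log|x|$ will do. For $V\in H^1$ satisfying the wall condition, put
\begin{equation}\label{mult}
\cH V=e^{-\mu x}V+\Lambda\e\,(\chi\Phi,\psi),\qquad \Phi=\int_{s_0}^sP\,ds',\quad \psi=\int_s^{s_1}\chi w\,ds',
\end{equation}
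where $\Lambda>0$ is a constant. Note that $\e\norm\Phi_0+\e\norm\psi_0+\e^{1/2}|\psi|_0\lesssim\norm V_0$. We claim that, for suitable $\Lambda,\theta,\kappa'$ and some $c_1>0$,
\begin{equation}\label{coer}
\begin{split}
\cQ(V)&:=-\langle AV,\p_s\cH V\rangle-\langle V,\D\cH V\rangle\\
&\ge c_1\e\norm V_0^2+\frac12\int_{\Sigma^-}e^{-\mu x}AV\cdot V-\frac12\int_{\Sigma^+}e^{-\mu x}AV\cdot V .
\end{split}
\end{equation}
The term $e^{-\mu x}V$ contributes the two boundary integrals and, by \eqref{pos},
\[
\frac12\int_\M e^{-\mu x}(\p_sA+\mu\e A)V\cdot V\ge2c_1\e\norm V_0^2-C\e\norm V^2_{L^2(x\le-2\eta)} .
\]
The term $(\chi\Phi,\psi)$ contributes nothing through $\D$, because
\[
-\langle P,\di\psi\rangle=\langle\p_s\nabla\Phi,\psi\rangle=\langle\chi\nabla\Phi,w\rangle .
\]
Its contribution is therefore $\Lambda\e$ times
\[
\int_\M\chi\,(-aP^2+Gw\cdot w)-\e\int_\M\chi'(x)(aP+\beta\cdot w)\Phi .
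\]
On the support of $\chi$ we have $a_0<0$ and $|\chi'a_0|\lesssim\theta$. So this expression is at least
\[
c_2\norm V^2_{L^2(x\le-2\eta)}-C\big(\theta+\kappa'+\kappa'\sup|\chi'|\big)\norm V_0^2,
\]
with $c_2>0$ and $C$ independent of $\theta$. Choosing $\Lambda$ large, then $\theta$ small, and then $\kappa'$ small proves \eqref{coer}.

\step{Step 2. The estimate.} Integrating by parts, $\langle\hat LV,\cH V\rangle$ equals $\cQ(V)$ plus $\int_{\Sigma^+}AV\cdot\cH V-\int_{\Sigma^-}AV\cdot\cH V$. Since $A>0$ on $\Sigma^+$,
\[
\langle F,\cH V\rangle\ge c_1\e\norm V_0^2-\frac12\int_{\Sigma^-}e^{-\mu x}AV\cdot V-\Lambda\e\int_{\Sigma^-}\alpha\cdot\psi .
\]
Together with \eqref{entry} and Young's inequality, this gives \eqref{low}.

\step{Step 3. A weak solution.} From now on constants may depend on $\e$ and $A$. Let $Z$ be smooth, with $Z=0$ on $\Sigma^+$, $Z_1=0$ on $\Sigma^-$, and $Z_2\cdot\nu=0$ on the wall. Put $\hat L^*Z=-A\p_sZ-\D Z$.

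The equation $\cH V=Z$ is a pair of linear ordinary differential equations in $s$ for $\Phi$ and $\psi$, with $\Phi(s_0)=0$ and $\psi(s_1)=0$; the second is a Volterra equation for $w$. Its solution $V$ is smooth and satisfies the wall condition. Moreover $V=0$ on $\Sigma^+$ and $P=0$ on $\Sigma^-$. Since $\cQ(V)=\langle V,\hat L^*Z\rangle$, inequality \eqref{coer} gives
\[
\norm Z_0+|Z|_0\le C(\norm V_0+|w|_0)\le C\norm{\hat L^*Z}_0 .
\]
By the Hahn--Banach theorem there is a function in $L^2$, which we now call $V=(P,w)$, such that for all these $Z$
\begin{equation}\label{weak}
\langle V,\hat L^*Z\rangle=\langle F,Z\rangle+\int_{\Sigma^-}\alpha\cdot Z_2 .
\end{equation}

\step{Step 4. Regularity in the subsonic region.} Let $\Phi=\int_{s_0}^sP$ and $\Gamma=\alpha+\int_{s_0}^sF_2$. The field $\Gamma$ is smooth and odd. Taking $Z_1=0$ in \eqref{weak} shows that $(AV)_2+\nabla\Phi=\Gamma$. So $\Phi\in H^1$, $\Phi=0$ on $\Sigma^-$, and
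\begin{equation}\label{scalar}
w=G^{-1}(\Gamma-\nabla\Phi-\beta\p_s\Phi),\qquad \p_s(a\p_s\Phi+\beta\cdot w)+\di w=F_1 .
\end{equation}
The second equation is \eqref{weak} with $Z_2=0$, and it holds with the natural boundary condition on the wall.

For $x\le-\eta/2$ we have $a<0$, so \eqref{scalar} is a uniformly elliptic equation for $\Phi$ in divergence form. Near the edge, the odd reflection of $\Phi$ solves the reflected equation, whose coefficients and data are smooth. Elliptic regularity shows that $V$ is smooth up to the boundary for $x<-\eta/2$, with $P$ even and $w$ odd.

\step{Step 5. Regularity in $s$ across the throat.} The function $\zeta V$ is a weak solution of $\hat L(\zeta V)=\tilde F$, where $\tilde F=\zeta F+(\p_s\zeta)AV$ is smooth by Step 4. Extend $A$ and $\tilde F$ smoothly to $\mathbb R\times\Sigma$ with compact support, keeping $A$ symmetric and $\tilde F=0$ for $x\le-2\eta$. Let $\omega(s)>0$ be smooth, equal to $e^{-\mu x}$ near the support of $A$, and constant near $\pm\infty$.

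Fix $k$. By \eqref{pos} there is a smooth $\vartheta(s)\ge0$, zero for $-2\eta\le x\le\ell$ and constant near $\pm\infty$, such that
\begin{equation}\label{posk}
(j+\tfrac12)(\p_sA+\mu\e A)+\vartheta\ge c_3I>0\qquad\text{on }\mathbb R\times\Sigma,\quad 0\le j\le k .
\end{equation}
Let $\mathcal T$ consist of the fields in $H^\infty(\mathbb R\times\Sigma)$ satisfying the wall condition. For $Z\in\mathcal T$, pair $\p_s^j(\hat L+\vartheta)Z$ with $\omega^{2j+1}\p_s^jZ$. The terms quadratic in $\p_s^jZ$ are given by the matrix in \eqref{posk}. The other terms involve lower $s$-derivatives only, since $\D$ commutes with $\p_s$. So for $\lambda_0\gg\dots\gg\lambda_k>0$, the operator $\mathcal A=\sum_j\lambda_j(-\p_s)^j\omega^{2j+1}\p_s^j$ satisfies
\[
\langle Z,(\hat L^*+\vartheta)\mathcal AZ\rangle\ge c_4\norm Z^2_{H^k(\mathbb R;L^2(\Sigma))},\qquad c_4>0 .
\]
Lions' form of the Lax--Milgram lemma \cite[Ch.~III]{Li} requires only coercivity on the test space, and continuity in the first argument for each fixed test function. It gives $W\in H^k(\mathbb R;L^2(\Sigma))$ with $\langle W,(\hat L^*+\vartheta)\mathcal AZ\rangle=\langle\tilde F,\mathcal AZ\rangle$ for all $Z\in\mathcal T$. The operator $\mathcal A$ is a positive elliptic operator in $s$ alone, so it maps $\mathcal T$ onto itself. Hence $(\hat L+\vartheta)W=\tilde F$ weakly.

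Extend $\zeta V$ by zero to the left. Then $W-\zeta V$ is an $L^2$ solution of the homogeneous equation for $s<s_1$. Mollify it in $s$. This preserves the wall condition and commutes with $\D$, and the other commutators tend to zero in $L^2$ by Friedrichs' lemma. Thus the energy identity holds with weight $\omega\xi$, where $\xi(s)$ decreases from $1$ to $0$ just before $s_1$. Since $A>0$ there, the term containing $\xi'$ has the same sign as \eqref{posk} with $j=0$. Hence $W=\zeta V$ for $s<s_1$. As $k$ is arbitrary, $V\in C^\infty([s_0,s_1];L^2(\Sigma))$.

\step{Step 6. Regularity in $y$.} We now know that $\Phi\in C^\infty([s_0,s_1];H^1(\Sigma))$. On each section, \eqref{scalar} is a conormal problem for the elliptic operator $\di(G^{-1}\nabla\,\cdot\,)$. If $\Phi$ is smooth in $s$ with values in $H^j(\Sigma)$, then $\Gamma-\beta\p_s\Phi$ is smooth with values in $H^j$, and $\p_s(AV)_1$ is smooth with values in $H^{j-1}$. So $\Phi$ is smooth with values in $H^{j+1}$. By induction $V\in\cS$, and \eqref{weak} gives \eqref{cons} and \eqref{linbc}.
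\end{proof}

\section{Solvability of nonlinear problem and main results}

\begin{thm}\label{main}
There are positive constants $\delta_0,\delta_1,C$, independent of $\e\in(0,1]$, such that the following holds. If
\begin{equation}\label{small}
[b]+\e^{-1/2}\big(|\tau|_m+|K_0-\bar K|_m\big)\le\delta\le\delta_0\e ,
\end{equation}
then problem \eqref{euler}, \eqref{bc} has a solution $\U\in H^m(\M)\subset C^1(\M)$ with
\[
\norm{\U-\bar\U}_m\le C\delta .
\]
It is the only $C^1$ solution with $\norm{\U-\bar\U}_{C^1}\le\delta_1\e$. Its sonic points form a $C^1$ graph over $\Sigma$ contained in $\{|x|\le C\delta\}$. The flow is subsonic upstream of this graph and supersonic downstream. If $K_0=\bar K$ and $\tau$ is exact, it is a potential flow.
\end{thm}

\begin{rem}
Take $\Sigma=\mathbf S^1$, $h=n^2dy^2$, $\e=\ell=1$, $b=0$, $K_0=\bar K$, $m=3$ and $\tau$ exact. This recovers the theorem of \cite{YH}, with the entry potential in $H^4$ instead of $H^5$, and without monotonicity or global convexity of $n$. The proof in \cite{YH} also uses $(\gamma-3)\bar M^2+4>0$, which bounds the Mach number when $\gamma<3$. No such bound is needed here.
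\end{rem}

We turn to real nozzles. Let $D(x)\subset\mathbb R^{d-1}$, $-1\le x\le1$, be the images of a bounded smooth connected domain under a smooth family of embeddings. Assume that $D(x)$ is constant near $x=-1$ and that its volume $n(x)$ satisfies \eqref{throat}. Let $\Sigma=\overline{D(-1)}$, fix $\Sigma_0$ as before, and put
\[
\Omega_\e=\{(t,z)\in\mathbb R\times\mathbb R^{d-1}:|\e t|\le1,\ z\in\overline{D(\e t)}\}.
\]
Let $\varphi(x,\cdot)$ be the solution with mean zero of $\Delta_z\varphi=n'/n$ in $D(x)$ whose normal derivative is the normal velocity of $\p D(x)$. It exists because that velocity has integral $n'(x)$. The quasi-one-dimensional flow, with its velocity turned to follow the wall, is
\[
\U_\e(t,z)=\big(\bar\rho(\e t),\ \bar q(\e t)\,(1,\e\nabla_z\varphi(\e t,z)),\ \bar p(\e t)\big).
\]

\begin{thm}\label{real}
There are positive constants $\e_0,\delta_2,\delta_3,C$ such that the following holds. If $\e\le\e_0$ and $\varsigma:=|\tau|_m+|K_0-\bar K|_m\le\delta_2\e^{3/2}$, then the Euclidean problem \eqref{euler}, \eqref{bc} in $\Omega_\e$ has a solution $\U\in H^m(\Omega_\e)$ with
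\begin{equation}\label{error}
\norm{\U-\U_\e}_{C^1}\le C(\e^2+\e^{-1/2}\varsigma).
\end{equation}
It is the only $C^1$ solution with $\norm{\U-\U_\e}_{C^1}\le\delta_3\e$. The axial velocity $u_1$ is positive everywhere and exceeds $c$ at the exit. The flow passes from subsonic to supersonic across a single $C^1$ hypersurface, on which $|\e t|\le C(\e^2+\e^{-1/2}\varsigma)$.
\end{thm}

No symmetry of the sections is assumed. The order $\e^2$ in \eqref{error} is optimal. Indeed, for $D(x)=(-n(x)/2,n(x)/2)$, the momentum equation gives $|\p_zp|=\rho q^2\e^2n''(0)/2$ on the wall at the throat, whereas $\p_z\bar p=0$.

\begin{proof}[Proof of Theorem \ref{main}]
We first suppose that $\tau$ and $K_0$ are smooth.

\step{Step 1. The iteration.} Let $\mathcal C=\{\tilde V\in\cS:\tn{\tilde V}\le C_1\delta\}$, with $C_1$ to be chosen. Given $\tilde V=(\tilde P,v)\in\mathcal C$, solve $XK=0$ with $K=K_0$ on the entry. Then $K$ is smooth and even. By \eqref{transport}, $\norm{K-\bar K}_m\lesssim\delta$ if $C_1\delta_0$ is small.

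Evaluate $A$, $F$ and $\alpha$ at $(\tilde V,K-\bar K,b)$. For small $\delta_0$, Theorem \ref{linthm}(ii) applies and gives a solution $V=T\tilde V\in\bar\cS$. By \eqref{F} and \eqref{alpha},
\[
\norm F_m\le C\e\delta+C(C_1)\delta^2,\qquad |\alpha|_m\le C\e^{1/2}\delta+C(C_1)\delta^2 .
\]
So $\tn V\le(C+C(C_1)\delta_0)\delta$, with $C$ independent of $C_1$. Choose $C_1$ large and then $\delta_0$ small, so that $\tn V\le C_1\delta/2$. Then $V$ is a limit of elements of $\mathcal C$.

\step{Step 2. Contraction.} Consider two inputs $\tilde V^i$, $i=1,2$, with corresponding $K^i,L^i,F^i,\alpha^i$ and outputs $V^i$. Suppose that the $C^1$ norms of $\tilde V^i$, $V^i$, $K^i-\bar K$ and $b$ are at most $r\e$, with $r$ small. Since $X^1(K^1-K^2)=-(v^1-v^2)\cdot\nabla K^2$, inequality \eqref{transport} gives $\norm{K^1-K^2}_0\lesssim r\norm{\tilde V^1-\tilde V^2}_0$. Next,
\begin{align*}
L^1(V^1-V^2)&=F^1-F^2-(L^1-L^2)V^2,\\
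(A^1(V^1-V^2))_2&=\alpha^1-\alpha^2-((A^1-A^2)V^2)_2\qquad\text{on }\Sigma^-.
\end{align*}
In $L^2$, the right sides are $O(r\e\norm{\tilde V^1-\tilde V^2}_0)$ and $O(r\e|\tilde V^1-\tilde V^2|_0)$, respectively. By Theorem \ref{linthm}(i),
\begin{equation}\label{contr}
\norm{V^1-V^2}_*\le Cr\norm{\tilde V^1-\tilde V^2}_* .
\end{equation}

\step{Step 3. Existence and uniqueness.} For small $\delta_0$, the map $T$ extends to a contraction of the closure of $\mathcal C$ in $\norm\cdot_*$. Let $V$ be its fixed point, and choose $\tilde V_j\in\mathcal C$ tending to $V$. The sequences $\tilde V_j$, $T\tilde V_j$ and $K_j$ converge in $L^2$ and are bounded in $H^m$. So they converge in $C^1$, and the limit solves \eqref{sys} and \eqref{alpha}. It satisfies $\norm{\U-\bar\U}_m\lesssim\delta$.

Data in $H^m$ can be approximated by smooth data with $\tau$ supported in $\Sigma_0$. The uniform bound and compactness then give a solution for such data too.

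The proof of \eqref{contr} uses only $C^1$ bounds, so it applies to two $C^1$ solutions, with $\tilde V^i=V^i$. This proves uniqueness for small $\delta_1$. We decrease $\delta_0$ so that the constructed solution lies in this class.

\step{Step 4. Properties of the flow.} We have $\norm{M-\bar M}_{C^1}\lesssim\delta\le\delta_0\e$. Also $\p_s\bar M\gtrsim\e$ near $x=0$, and $\bar M$ stays away from $1$ elsewhere. The statement on sonic points follows from the implicit function theorem.

If $K_0=\bar K$, then $K$ is constant, and the momentum equation says that $i_u\,du^\flat=0$, where $u^\flat=g(u,\cdot)$. So $du^\flat$ is transported by the flow. If $\tau$ is exact, $du^\flat$ vanishes at the entry and hence everywhere. Since $\M$ retracts onto the entry, $u^\flat$ is exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
\emph{Step 1. Coordinates.} Extend $D(x)$ slightly beyond some $\ell>1$, keeping \eqref{throat}. As in Moser's argument \cite{Mo}, define $\Psi$ by
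\[
\p_x\Psi=\nabla_z\varphi(x,\Psi),\qquad\Psi(-1,y)=y .
\]
Then $\Psi(x,\cdot)$ maps $\Sigma$ onto $\overline{D(x)}$ with Jacobian $n(x)/n(-1)$. The pullback $h(x)$ of the Euclidean metric therefore satisfies the assumptions of Section 2, since a constant factor in $n$ is irrelevant.

Put $\phi(x,y)=\varphi(x,\Psi(x,y))$. In the coordinates $(t,y)$ given by $z=\Psi(\e t,y)$, the Euclidean metric is
\[
(1+\e^2|\p_x\Psi|^2)\,dt^2+2\e\,dt\,d_y\phi+h(\e t).
\]
Substitute $t=s-\e\phi(\e s,y)$, so that $dt=(1-\e^2\p_x\phi)\,ds-\e\,d_y\phi$. The mixed terms of order $\e$ cancel, and the metric becomes $g_0+b$ with
\[
b=O(\e^2),\qquad b_0=O(\e^3).
\]
These bounds hold with all derivatives in $(x,y)$, and $b=0$ near the entry. Hence $[b]\lesssim\e^{3/2}$.

For small $\e$, the image of $\M$ contains $\Omega_\e$, with the same entry and wall. The image of $\bar\U$ differs from $\U_\e$ by $O(\e^2)$ in $C^1$. For small $\e_0$ and $\delta_2$, Theorem \ref{main} applies with $\delta=C(\e^{3/2}+\e^{-1/2}\varsigma)$ and gives a solution.

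\step{Step 2. The error.} Write $k_2\cdot b=\e^2\omega(x,y)$, and let $\bar\omega(x)$ be the mean of $\omega$ over $\Sigma$. Solve $\di\nabla\xi=-\p_x(\omega-\bar\omega)$ on $\Sigma$, with zero Neumann data and mean zero. Put
\[
P_*=-\e^2\,\frac{\bar\omega(x)-\bar\omega(0)}{a_0(x)},\qquad w_*=\e^3\nabla\xi,\qquad V_*=(P_*,w_*).
\]
Since $a_0$ has a simple zero, $V_*$ is $O(\e^2)$ with all derivatives in $(x,y)$. Near the entry $P_*$ is constant and $w_*=0$, so $V_*\in\cS$. By construction,
\[
L_0V_*=\big(-\p_s(k_2\cdot b),\ O(\e^4)\big).
\]
In Step 1 of the previous proof we therefore have, by \eqref{F} and \eqref{alpha},
\[
\norm{F-LV_*}_m\lesssim\e^{1/2}\varsigma+\e^{7/2}+\delta^2,\qquad |\alpha-(AV_*)_2|_m\lesssim\varsigma+\delta^2 .
\]
Theorem \ref{linthm} gives
\[
\tn{T\tilde V-V_*}\lesssim\e^{-1/2}\varsigma+\e^{5/2}+\e^{-1}\delta^2\lesssim\e^2+\e^{-1/2}\varsigma
\]
for every $\tilde V\in\mathcal C$. The resulting $C^1$ bound passes to the fixed point, and by approximation to $H^m$ data. Since also $\norm{K-\bar K}_m\lesssim\e^{-1/2}\varsigma$, this proves \eqref{error}. The statements on $u_1$ and on the sonic hypersurface follow.

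\step{Step 3. Uniqueness.} By Theorem \ref{main} with $\ell=1/2$, two solutions in the stated class agree for $\e t\le1/4$. For $\e t\ge1/4$ both satisfy $u_1>c$. There the Euler system in the variables $(p,u,S)$ is symmetric hyperbolic, with $t$ as time. In the $L^2$ energy identity for the difference, the wall term vanishes by the slip condition. Gronwall's inequality completes the proof.
\end{proof}

Finally we show that the smallness of $\e$ cannot be removed from Theorem \ref{real}, even if \eqref{error} is given up. The mechanism is the classical one of a compression ramp \cite{CF}.

\begin{prop}\label{counter}
Let $d=2$, and let $n\ge1$ be smooth, constant near $x=-1$, and satisfy \eqref{throat}. There is a smooth function $f$ such that $D(x)=(f(x),f(x)+n(x))$ satisfies the assumptions of Theorem \ref{real} and has the following property. For $\e=1$, $\tau=0$ and $K_0=\bar K$, problem \eqref{euler}, \eqref{bc} has no $C^1$ solution with $\rho>0$ and $u_1>0$ in $\Omega_1$ and with $u_1>c$ at the exit.
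\end{prop}

\begin{proof}
Choose $0\le f\le1/4$ with $f=0$ on $[-1,1/2]$ and $f'(1)=\cot\iota$, where $\iota>0$ is small. Suppose that a solution exists. Every streamline comes from the entry, so $K=\bar K$ and the planar flow is irrotational.

Let $\theta\in(-\pi/2,\pi/2)$ be the flow angle. Where $M>1$, let $\vartheta=\arcsin(1/M)$ be the Mach angle, and let $\varpi(\vartheta)$ be the supremum of the Prandtl--Meyer function minus its value. The function $\varpi$ is positive and strictly increasing, with $\varpi(0+)=0$. The Riemann invariant $\theta-\varpi(\vartheta)$ is constant on the characteristics $dz/dt=\tan(\theta-\vartheta)$ \cite{CF}.

Follow this characteristic backward from $(1,f(1))$. At that point $\theta=\pi/2-\iota$, and $u_1>c$ means that $\vartheta<\iota$. So on the characteristic
\[
\theta-\varpi(\vartheta)>\pi/2-\iota-\varpi(\iota).
\]
Since $\theta<\pi/2$, for small $\iota$ this forces $\vartheta<\pi/8$ and $\theta>3\pi/8$. Thus the characteristic stays in the supersonic region and has slope greater than $1$.

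For $t$ slightly less than $1$ it lies above the lower wall, because $\theta-\vartheta<\theta$. As $0\le f\le1/4$ and $n\ge1$, it misses the upper wall and meets the lower wall at a largest $t_1\in(1/2,1)$. Its slope there must be at least $f'(t_1)$. But that slope is $\tan(\theta-\vartheta)<\tan\theta=f'(t_1)$, a contradiction.
\end{proof}

\end{document}
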